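# THE $M/GI/N$ QUEUE IN THE HALFIN–WHITT REGIME, UNIFORMLY OVER ALL SERVICE TIME DISTRIBUTIONS

Claude

*Autonomous unpublished manuscript*

We prove that the Halfin–Whitt approximation to the stationary $M/GI/N$ queue is accurate for all service time distributions simultaneously. The approximation is the minimal stationary solution of Reed's convolution equation, driven by a Gaussian process. At offered load $\lambda$, it gives the probability of delay and the distribution function of the number of idle servers with error at most $C\lambda^{-1/100}$, where $C$ is an absolute constant. It gives the waiting time distribution with error at most $C(1+\beta^{-2})\lambda^{-1/100}$, where $\beta$ is the safety staffing coefficient. The service time distribution needs only a finite mean, and none of its other features enters either bound. In particular, it may change arbitrarily with the number of servers.

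**1. Introduction.** Square-root staffing rests on limit theorems in which the service time distribution is fixed while the number of servers grows. These theorems do not say how large the system must be before the approximation is accurate, and one might expect the answer to depend heavily on the distribution. We show that, for Poisson arrivals, one size suffices for every distribution.

Consider a first come first served queue with $N$ servers, Poisson arrivals of rate $\lambda<N$, and i.i.d. service times whose distribution $F$ has mean one. Set

$$\beta=(N-\lambda)/\sqrt\lambda .$$

In the Halfin–Whitt regime, $\lambda$ is large and $\beta$ is of order one.

Halfin and Whitt [12] found the steady-state limit for exponential service times. Steady-state limits were later obtained for deterministic service [14], for exponential service with an atom at zero [22], and for lattice service with finite support [9]. Reed [19] proved convergence on finite time intervals for every fixed $F$ with finite mean; see also [18]. For general $F$, tightness in steady state was shown under a $2+\epsilon$ moment by Gamarnik and Goldberg [8], and under a $1+\epsilon$ moment by Goldberg and Li [10]. Aghajani and Ramanan [1] proved steady-state convergence under a $3+\epsilon$ moment and smoothness conditions on the hazard rate.

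Error bounds are known for exponential service [5] and for phase-type service with abandonment [4], where the constant depends on the distribution. The bounds of Li and Goldberg [16] and Hong [13] are uniform in $N$, but they concern the size of the queue rather than the error of an approximation. Dependence on $F$ is a practical issue, because job sizes in computer systems span many orders of magnitude. For such workloads, two moments do not determine the mean delay even approximately [11].

To describe our results, let $Z$ be the stationary centered Gaussian process with covariance $\mathbb E[Z(0)Z(t)]=\int_{|t|}^\infty(1-F(s))\,ds$. Let $Y$ be the minimal solution of

$$Y(t)=Z(t)-\beta+\int_{[0,\infty)}Y^+(t-s)\,F(ds),\qquad t\in\mathbb R. \tag{1.1}$$

This is the stationary form of the equation in [19], and a version for finitely supported $F$ appears in [17]. Let $I$ and $W$ be the stationary number of idle servers and the stationary waiting time. Theorems 5.1 and 5.2 state that

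$$\sup_{v\ge0}\big|\mathbb P(I\le v\sqrt\lambda)-\mathbb P(Y^-(0)\le v)\big|\le C\lambda^{-1/100} \tag{1.2}$$

and

$$\sup_{t\ge0}\big|\mathbb P(W>t)-\mathbb P(Y(0)>t\sqrt\lambda)\big|\le C(1+\beta^{-2})\lambda^{-1/100}. \tag{1.3}$$

Here $C$ does not depend on $N$, $\lambda$ or $F$. The exponent is not optimized. Our concern is the uniformity.

Two difficulties arise that are absent when $F$ is fixed. First, waiting times can be far longer than a substantial part of the service times. The noise created by delaying customers is then as large as the noise that drives (1.1). We show that, up to a small error, it can be absorbed by a small relative change in the queue length.

Second, the load can be spread over so many time scales that each carries only a few customers. The infinite-server process is then far from Gaussian on every individual scale. We show that the number of idle servers evolves approximately as a Markov martingale when scales are added from the longest to the shortest. We then apply Lindeberg's replacement method to this chain.

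Several tools are classical. The comparison with the infinite-server queue comes from [19]. The iteration that solves (1.1) is a form of the filling scheme of Chacon and Ornstein [6], and its contraction property is in the spirit of Crandall and Tartar [7]. Our resolvent correctors follow Kipnis and Varadhan [15].

Section 2 derives the system equations, and Section 3 studies the map defined by (1.1). Section 4 deals with the first difficulty. Section 5 deals with the second and proves (1.2) and (1.3). Section 6 lists open questions, and the Appendix contains the auxiliary proofs.

1.1. *Notation.* Processes are indexed by $\mathbb R$, measurable and jointly stationary. Identities hold almost surely at each fixed time, and we usually omit the time argument $0$. We write

$$\|f\|=\mathbb E|f(0)|,\qquad \|f\|_2=(\mathbb Ef(0)^2)^{1/2},\qquad Pf(t)=\int f(t-s)F(ds).$$

The operator $P$ preserves order, constants and expectations. We put $v^\pm=\max(\pm v,0)$ and $g(t,s)=1\{0\le t<s\}$. The Wasserstein distance of order one is denoted by $d_1$.

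The letter $C$ denotes absolute constants. Since (1.2) and (1.3) are trivial for bounded $\lambda$, we assume that $\lambda$ exceeds a large absolute constant. We fix

$$a=\lambda^{1/40},\qquad n=\lceil a^4\rceil,\qquad \varepsilon=a^{-5},\qquad R=\varepsilon^{-5},\qquad h=\lambda^{-1/100}.$$

The *load* of a set $J$ of service times is $\ell(J)=\int_J sF(ds)$. Thus $\ell$ is a probability measure on $(0,\infty)$. Let $s_j$ be its $j/n$-quantile for $1\le j<n$, and put $s_0=0$, $s_n=\infty$.

**2. System equations for the $M/GI/N$ queue.** The arrival and service times form a Poisson process $\Pi$ of intensity $\lambda\,du\,F(ds)$. Let $W(u)$ be the stationary virtual waiting time just before any arrival at time $u$, given by the Loynes construction [2, Chapter 2]. We use three standard properties of this construction.

- $W$ is a finite, predictable, shift-equivariant functional of $\Pi$.
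- The map $u\mapsto u+W(u)$ is nondecreasing, and all servers are busy on $[u,u+W(u))$.
- Adding a customer makes no other customer enter service earlier.

Since arrivals are Poisson, $W(0)$ has the law of a typical customer's waiting time.

Let $Q$ be the number of customers in the system and $I=(N-Q)^+$. Let $X$ be the number in the infinite-server queue fed by $\Pi$. Then $X\le Q$, the variable $X(0)$ is Poisson with mean $\lambda$, and

$$X(t)=\int g(t-u,s)\,d\Pi,\qquad N-I(t)=\int g(t-u-W(u),s)\,d\Pi .$$

We measure the backlog by

$$L(t)=\lambda\int1\{u\le t<u+W(u)\}\,du .$$

Define also

$$\begin{aligned}\Delta(t,u,s)&=g(t-u-W(u),s)-g(t-u,s)\\&=1\{u\le t-s<u+W(u)\}-1\{u\le t<u+W(u)\}\end{aligned}\tag{2.1}$$

and

$$M(t)=\int\Delta(t,u,s)\,\big(\Pi(du,ds)-\lambda\,du\,F(ds)\big).$$

The first identity below is a variant of Reed's system equation [19, (2.8)].

**PROPOSITION 2.1.** *The variable $L/\lambda$ has the law of $W$. Moreover, $LI=0$, $\mathbb EI=N-\lambda$, and*

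$$L-I=X-N+M+PL. \tag{2.2}$$

*For every $c\ge0$,*

$$\|(1-P)L\|\le3\sqrt\lambda,\qquad \mathbb E[P(L-c)^+;\,L\le c]\le3\sqrt\lambda . \tag{2.3}$$

PROOF. Monotonicity of $u+W(u)$ gives

$$\{L>\lambda r\}\subset\{W(-r)>r\}\subset\{L\ge\lambda r\}.$$

This proves the first claim. If $L>0$, then all servers are busy, so $LI=0$.

By stationarity,

$$\mathbb E\int g(t-u-W(u),s)\,du=s. \tag{2.4}$$

Hence $\mathbb E(N-I)=\lambda$, and the isometry for compensated integrals gives $\|M\|_2^2\le2\lambda$. The first line of (2.1) integrates against $\Pi$ to $N-I-X$. The second integrates against $\lambda\,du\,F(ds)$ to $PL-L$. This proves (2.2), and shows that $PL-L$ is integrable.

The variable $X-N+I$ has mean zero and is at most $(X-\lambda)^+$. Its norm is therefore at most $\sqrt\lambda$, which gives the first bound in (2.3).

Finally, $(1-P)(L\wedge c)$ has mean zero. It is nonnegative on $\{L>c\}$, and it equals $(1-P)L+P(L-c)^+$ on $\{L\le c\}$. The second bound follows from the first. $\square$

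We never assume that $L$ is integrable.

**3. Regulator map results.** For an integrable process $\xi$, set

$$Y_0=\xi,\qquad Y_{k+1}=\xi+PY_k^+ .$$

This sequence increases to the minimal solution $Y[\xi]\in(-\infty,\infty]$ of $Y=\xi+PY^+$. Write $\Phi[\xi]=Y[\xi]^-$. The results of this section are proved in the Appendix.

**PROPOSITION 3.1.** *The map $Y[\cdot]$ is monotone, subadditive and convex, and $Y[\xi+c]\ge Y[\xi]+c$ for constants $c\ge0$. Furthermore,*

$$\|\Phi[\xi]-\Phi[\xi']\|\le\|\xi-\xi'\|, \tag{3.1}$$

$$\mathbb P\big(Y[\xi']>Y[\xi+c]\big)\le\|\xi-\xi'\|/c\qquad\text{for }c>0, \tag{3.2}$$

$$Y[\xi+(1-P)\chi]\le Y[\xi]+2B\qquad\text{if }|\chi|\le B. \tag{3.3}$$

We use two noises, both with variance measure $du\,F(ds)$. One is $\lambda^{-1/2}(\Pi-\lambda\,du\,F(ds))$, and the other is Gaussian white noise $\Gamma$. For either noise $\mathcal N$ and a Borel set $J\subset(0,\infty)$, put

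$$Z_J(t)=\int 1_J(s)\,g(t-u,s)\,\mathcal N(du,ds).$$

A superscript $\Pi$ or $\Gamma$ specifies the noise, and we omit $J$ when $J=(0,\infty)$. Thus $Z^\Pi=(X-\lambda)/\sqrt\lambda$, and the process in (1.1) is $Y[Z^\Gamma-\beta]$. Disjoint sets give independent processes, and $\|Z_J\|_2^2=\ell(J)$.

**PROPOSITION 3.2.** *Consider processes that are shift-equivariant functionals of one noise, where the Poisson points may carry independent marks. If $\mathbb E\xi\le0$, then $\mathbb E\Phi[\xi]=-\mathbb E\xi$. If $\mathbb E\xi<0$, then $Y[\xi]$ is finite, and it is the only finite solution of $Y=\xi+PY^+$ with $\mathbb EY^-=-\mathbb E\xi$.*

The next two lemmas approximate a noise term by $(1-P)\chi$, with control on the size of the *corrector* $\chi$.

**LEMMA 3.1.** *Let $\mathcal N'$ be a part of either noise, with variance measure $du\,F'(ds)$, where $F'\le F$ is supported on $[0,\sigma]$. Let*

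$$D(t)=\int g(t-u-w(u),s)\,\mathcal N'(du,ds),$$

*where $w=0$ or, in the Poisson case, $w=W$. For each $q>0$ there is a process $\chi$ with*

$$D=(1-P)\chi+q\chi,\qquad \|\chi\|_2^2\le2\sigma/q .$$

**LEMMA 3.2.** *Let $\chi$ be integrable, let $B\ge0$ be a finite process with $(1-P)B$ integrable, and put $\hat\chi=(-B)\vee(\chi\wedge B)$. Then*

$$\|(1-P)(\chi-\hat\chi)\|\le2\,\mathbb E\big[|(1-P)\chi|;\,|\chi|>B\big]+2\|(1-P)B\| .$$

Take $q=\varepsilon^2/\sigma$ and $B=\sigma/\varepsilon^2$ in these lemmas, and use the Cauchy–Schwarz and Chebyshev inequalities. For every $J\subset(0,\sigma]$ we obtain a process $\chi$ such that

$$|\chi|\le\sigma/\varepsilon^2,\qquad \|Z_J-(1-P)\chi\|\le C\varepsilon . \tag{3.4}$$

**4. Approximation by the infinite-server input.** We now remove $M$ from (2.2). Although $M$ need not be small, we have the following.

**THEOREM 4.1.** *There is a process $\xi^*$ such that*

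$$\|\xi^*-(Z^\Pi-\beta)\|\le Ch^2,\qquad \sqrt\lambda\,\Phi[\xi^*]=I,\qquad \big|\sqrt\lambda\,Y[\xi^*]^+-L\big|\le hL .$$

PROOF. Write $F=\sum_{j=1}^nF_j$, where $F_j$ is supported on $[s_{j-1},s_j]$ and $\int sF_j(ds)=1/n$. Split $\Pi$ accordingly, using independent marks at atoms of $F$. This gives $M=\sum_jM_j$.

The variable $M_j(0)$ is the terminal value of a martingale indexed by $u\le0$. Its jumps are bounded by one, and its predictable variation is continuous with terminal value

$$V_j=\lambda\iint\Delta(0,u,s)^2\,du\,F_j(ds).$$

By (2.4), $\|M_j\|_2^2=\mathbb EV_j\le2\lambda/n$. Stopping and Bernstein's inequality for martingales [21] give, for $v,r>0$,

$$\mathbb E[|M_j|;V_j\le v]\le\sqrt v,\qquad \mathbb P(|M_j|>r,\,V_j\le v)\le2e^{-r^2/(2(v+r))}. \tag{4.1}$$

For $1<j<n$, apply Lemma 3.1 to both terms in the first line of (2.1), with $q_j=\varepsilon^2/s_j$. We obtain

$$M_j=(1-P)\chi_j+q_j\chi_j,\qquad \|\chi_j\|_2\le3\sqrt\lambda\,s_j/\varepsilon .$$

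Let $\hat\chi_j$ be $\chi_j$ truncated at $\pm\varepsilon L$, and let $\hat\chi=\sum_{1<j<n}\hat\chi_j$. Then $\hat\chi$ is integrable and $|\hat\chi|\le n\varepsilon L\le hL$. Lemma 3.2 and (2.3) yield

$$\|M-(1-P)\hat\chi\|\le \frac{C\sqrt\lambda}{a}+2\sum_{1<j<n}\mathbb E\big[|M_j|;\,|\chi_j|>\varepsilon L\big]. \tag{4.2}$$

The first term accounts for $M_1$, $M_n$, the terms $q_j\chi_j$, and the terms $\varepsilon\|(1-P)L\|$. Put $c_j=\lambda s_j/a^6$, and split the $j$th expectation according to the size of $L$.

*Short queues: $L\le c_{j-1}$.* The total mass of $F_j$ is at most $1/(ns_{j-1})$. On this event, the second line of (2.1) therefore gives

$$V_j\le\int\big(L(-s)+L(0)\big)F_j(ds)\le P(L-c_{j-1})^++\frac{2\lambda}{na^6}.$$

Let $v=4\lambda/(na^6)$. By (2.3),

$$\mathbb P(L\le c_{j-1},\,V_j>v)\le Cna^6/\sqrt\lambda\le Ca^{-10}.$$

By (4.1) and Cauchy–Schwarz, the contribution of all $j$ together is at most

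$$n\sqrt v+Cn\sqrt{\lambda/n}\,a^{-5}\le C\sqrt\lambda/a .$$

*Long queues: $L>c_j$.* Chebyshev's inequality gives

$$\mathbb P(|\chi_j|>\varepsilon c_j)^{1/2}\le 3a^6/(\varepsilon^2\sqrt\lambda)=3a^{-4}.$$

The total contribution is at most $Cn\sqrt{\lambda/n}\,a^{-4}\le C\sqrt\lambda/a$.

*Intermediate queues.* The events $E_j=\{c_{j-1}<L\le c_j\}$ are disjoint. Let

$$H=\sup_{s>0}\frac1s\int g(-u-W(u),s)\,du .$$

The integral is the mass of $(-s,0]$ under a stationary random measure, which has intensity one by (2.4). The maximal ergodic inequality, applied on successively finer dyadic grids, gives $\mathbb P(H>a^2)\le a^{-2}$. By Cauchy–Schwarz and disjointness,

$$\sum_j\mathbb E[|M_j|;E_j,\,H>a^2]\le\Big(\sum_j\|M_j\|_2^2\Big)^{1/2}\mathbb P(H>a^2)^{1/2}\le\sqrt{2\lambda}/a .$$

On $\{H\le a^2\}$, the first line of (2.1) gives $V_j\le v':=\lambda(1+a^2)/n$ for every $j$. Disjointness, (4.1) and a union bound now give

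$$\sum_j\mathbb E[|M_j|;E_j,\,H\le a^2]\le\mathbb E\max_j|M_j|1\{V_j\le v'\}\le C\big(\sqrt{v'\log n}+\log n\big).$$

Altogether, (4.2) is at most $C\sqrt{\lambda\log n}/a\le Ch^2\sqrt\lambda$. Define

$$\xi^*=Z^\Pi-\beta+\lambda^{-1/2}\big(M-(1-P)\hat\chi\big).$$

The process $L-\hat\chi$ is nonnegative and vanishes on $\{I>0\}$. By (2.2), $(L-\hat\chi-I)/\sqrt\lambda$ solves $Y=\xi^*+PY^+$. Its negative part has mean $\beta=-\mathbb E\xi^*$, so it equals $Y[\xi^*]$ by Proposition 3.2. $\square$

**5. Gaussian approximation results.** It remains to replace $Z^\Pi$ by $Z^\Gamma$.

5.1. *Separation of time scales.* In this subsection the noise is of either type. Fix $\sigma>0$ and $b_0>0$, and let

$$\xi=Z_J-b_0,\qquad \zeta=Z_{J'},\qquad J\subset[R\sigma,\infty),\qquad J'\subset(0,\sigma]. \tag{5.1}$$

Write $y=Y[\xi]^+$ and $x=\Phi[\xi]$. We show that the short jobs see the capacity $x$ left by the long jobs as if it were constant in time.

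Let $\tilde\zeta=(1-P)\chi$ be the approximation (3.4) to $\zeta$. For constants $b\ge0$, put

$$y_b=Y[\tilde\zeta-b]^+,\qquad i_b=\Phi[\tilde\zeta-b].$$

These processes are independent of $\xi$, and $\mathbb Ei_b=b$. With $T=\varepsilon^2R\sigma$, define

$$\hat x(t)=\varepsilon+\frac1T\int_t^{t+T}x(u)\,du,\qquad y'(t)=y_{\hat x(t)}(t),\qquad i'(t)=i_{\hat x(t)}(t).$$

**PROPOSITION 5.1.** *We have $\|\hat x-x\|\le C\varepsilon$ and $\|\Phi[\xi+\zeta]-i'\|\le C\varepsilon$. Moreover, there is a process $\xi'$ with*

$$\|\xi'-\xi-\zeta\|\le C\varepsilon,\qquad Y[\xi']^+=y+y' .$$

PROOF. The variance of $\xi(t)-\xi(0)$ is $2\int_J(|t|\wedge s)F(ds)\le2|t|/(R\sigma)$. Applying (3.1) to $\xi$ and its shift gives

$$\|x(t)-x(0)\|\le\sqrt{2|t|/(R\sigma)}. \tag{5.2}$$

Hence $\|\hat x-x\|\le C\varepsilon$. Since the derivative of $\hat x$ is $(x(t+T)-x(t))/T$, we also have

$$\|\hat x(t)-\hat x(0)\|\le C|t|/(\varepsilon R\sigma).$$

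By Proposition 3.1, the function $b\mapsto y_b(t)$ is convex and nonincreasing on $[0,\infty)$, with values in $[0,2\sigma/\varepsilon^2]$. It is therefore Lipschitz on $[\varepsilon,\infty)$ with constant $2\sigma/\varepsilon^3$. The equations for the $y_b$ give

$$y'-i'=\tilde\zeta-\hat x+r+Py',\qquad r(t)=\int\big(y_{\hat x(t)}-y_{\hat x(t-s)}\big)(t-s)\,F(ds).$$

Because $F$ has mean one, $\|r\|\le C/(\varepsilon^4R)=C\varepsilon$. Adding the equation $y-x=\xi+Py$, we find

$$(y+y')-i'1\{y=0\}=\xi'+P(y+y'), \tag{5.3}$$

where

$$\xi'=\xi+\tilde\zeta+(x-\hat x)+r+i'1\{y>0\}.$$

By independence, and because $x=0$ on $\{y>0\}$,

$$\mathbb E[i';y>0]=\mathbb E[\hat x;y>0]\le\|\hat x-x\|\le C\varepsilon .$$

Thus $\|\xi'-\xi-\zeta\|\le C\varepsilon$.

The two terms on the left of (5.3) are its positive and negative parts. The negative part has positive mean, since $\hat x\ge\varepsilon$ and $\mathbb P(y=0)>0$. This mean equals $-\mathbb E\xi'$, since $\mathbb E(\xi+x)=0$ and $y'$ is bounded. Proposition 3.2 identifies the left side of (5.3) with $Y[\xi']$. The bound on $\Phi[\xi+\zeta]-i'$ now follows from (3.1). $\square$

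5.2. *Idle servers and the probability of delay.* On a limited range of service times the two noises can be coupled directly. The following lemma is proved in the Appendix.

**LEMMA 5.1.** *If $J\subset[\sigma,\sigma R^{a^6+1}]$ for some $\sigma>0$, then there is a jointly stationary coupling with $\|Z^\Pi_J-Z^\Gamma_J\|\le C\varepsilon$.*

For an unrestricted range we compare distributions instead.

**PROPOSITION 5.2.** *For every Borel set $J\subset(0,\infty)$ and every $b_0>0$,*

$$d_1\big(\Phi[Z^\Pi_J-b_0],\,\Phi[Z^\Gamma_J-b_0]\big)\le C/a .$$

PROOF. Call the intervals $[R^k,R^{k+1})$, $k\in\mathbb Z$, *cells*. Call a cell *light* if its load is at most $a^{-6}$. At most $a^6$ cells are not light.

For each $1\le j<n$, delete the nearest light cell at or below the cell containing $s_j$, and the nearest light cell at or above it. The deleted load is at most $2na^{-6}$. By (3.1), removing these service times changes $\Phi$ by at most $C/a$ in norm.

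The remaining service times form $m\le2n+1$ intervals. Let $J_1,\dots,J_m$ be their intersections with $J$, listed in decreasing order. Successive intervals are separated by a factor of at least $R$. An interval containing one of $s_1,\dots,s_{n-1}$ consists of at most $a^6$ cells, so Lemma 5.1 applies to it. Every other interval has load at most $1/n$.

For either noise, let $K_j(b,\cdot)$ be the law of $\Phi[Z_{J_j}-b]$, $b\ge0$. This law has mean $b$, and by (3.1) it is $1$-Lipschitz in $b$ for $d_1$. Let $\mu_j$ be the law of $\Phi[Z_{J_1}+\dots+Z_{J_j}-b_0]$. Then $\mu_1=K_1(b_0,\cdot)$. Proposition 5.1, independence and (3.1) give $d_1(\mu_j,\mu_{j-1}K_j)\le C\varepsilon$. The kernels do not increase $d_1$, so

$$d_1(\mu_m,\ \delta_{b_0}K_1\cdots K_m)\le Cm\varepsilon\le C/a . \tag{5.4}$$

We next show that

$$d_1\big(K_j^\Pi(b,\cdot),K_j^\Gamma(b,\cdot)\big)\le C\varepsilon\qquad\text{for }b>1/a. \tag{5.5}$$

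When Lemma 5.1 applies to $J_j$, this follows from (3.1). Otherwise, $\zeta=Z_{J_j}$ satisfies $\mathbb E\zeta^4\le3n^{-2}+(n\lambda)^{-1}\le4n^{-2}$ for both noises. Since $\Phi[\zeta-b]$ is at most $(b-\zeta)^+$ and has the same mean as $b-\zeta$,

$$\|\Phi[\zeta-b]-(b-\zeta)\|\le2\,\mathbb E(\zeta-b)^+\le8n^{-2}b^{-3}\le C\varepsilon .$$

By (A.1) below, $d_1(\zeta^\Pi(0),\zeta^\Gamma(0))\le C/\sqrt\lambda$. This proves (5.5).

Let $f$ be $1$-Lipschitz with $f(0)=0$, and put $f_j=K^\Gamma_{j+1}\cdots K^\Gamma_mf$. Each $f_j$ is $1$-Lipschitz and satisfies $|f_j(b)|\le b$. Run the Markov chain $b_0,b_1,\dots,b_m$ with kernels $K^\Pi_j$. Let $\tau$ be the first $j$ with $b_j\le1/a$, or $m$ if there is none. Telescoping and (5.5) give

$$|\mathbb Ef_\tau(b_\tau)-f_0(b_0)|\le Cm\varepsilon .$$

The chain is a nonnegative martingale, so

$$|\mathbb Ef(b_m)-\mathbb Ef_\tau(b_\tau)|\le\mathbb E[b_m+b_\tau;\,\tau<m]\le2/a .$$

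The terminal laws of the two chains are thus within $C/a$, and (5.4) completes the proof. $\square$

We can now prove the first main result.

**THEOREM 5.1.** *There is an absolute constant $C$ such that (1.2) holds for all $0<\lambda<N$ and all $F$ with mean one. In particular,*

$$\big|\mathbb P(W>0)-\mathbb P(Y(0)>0)\big|\le C\lambda^{-1/100}.$$

PROOF. Theorem 4.1, (3.1) and Proposition 5.2 give $d_1(I/\sqrt\lambda,Y^-)\le Ch^2$. The two variables can therefore be coupled to differ by at most $h$, outside an event of probability $Ch$. It suffices to show that each gives probability at most $Ch$ to every interval $(v,v+h]$ with $v\ge0$.

For the Gaussian variable, write $Z(t)=Z(0)c(t)+Z'(t)$, where $c\ge0$ is the covariance function and $Z'$ is independent of $Z(0)$. Given $Z'$, the quantity $Y(0)-Z(0)=PY^+(0)-\beta$ is nondecreasing in $Z(0)$. Hence $Y(0)$ has a density bounded by $1/\sqrt{2\pi}$.

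For the queue, consider the points of $\Pi$ with $u\le0<u+s$. Realize them as the first $X(0)$ terms of an i.i.d. sequence. Condition on this sequence and on all other points of $\Pi$. Each additional term is a customer who is present at time $0$, and it makes no one leave earlier. Thus $Q(0)$ is a strictly increasing function of the Poisson variable $X(0)$. It follows that $\mathbb P(Q=k)\le C/\sqrt\lambda$ for every $k$, which gives the required bound.

The last assertion is the case $v=0$. $\square$

5.3. *The waiting time distribution.* Return to the setting (5.1), with $b_0>2h$, and fix $0<z\le\sigma$. Define the nondecreasing function

$$\psi(v)=\mathbb P(Y[\zeta+v]>z)\ \text{ for }v<0,\qquad \psi(v)=1\ \text{ for }v\ge0 .$$

**LEMMA 5.2.** *We have*

$$\mathbb P(Y[\xi+\zeta-h]>z)\le\mathbb E\psi(Y[\xi]+h)+Ch,$$

$$\mathbb E\psi(Y[\xi]-h)\le\mathbb P(Y[\xi+\zeta+3h]>z)+Ch .$$

PROOF. By Proposition 5.1, (3.2) and the inequality $\varepsilon\le h^2$,

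$$\mathbb P(Y[\xi+\zeta-h]>z)-Ch\le\mathbb P(y+y'>z)\le\mathbb P(Y[\xi+\zeta+h]>z)+Ch .$$

Applying (3.2) conditionally on $\xi$ gives

$$\psi(-x-h)-\theta\le\mathbb P(y'>z\mid\xi)\le\psi(-x+h)+\theta,$$

where $\theta=(\|\zeta-\tilde\zeta\|+|\hat x-x|)/h$ has mean at most $Ch$. Splitting on $\{y>0\}$ and $\{y=0\}$ proves the first assertion.

For the second, let $y^\circ=Y[\xi+2h]^+$ and $x^\circ=\Phi[\xi+2h]\le x$. The same bounds, applied to $\xi+2h$, give

$$\begin{aligned}\mathbb P(Y[\xi+\zeta+3h]>z)&\ge\mathbb P(y^\circ>z)+\mathbb E[\psi(-x^\circ-h);\,y^\circ\le z]-Ch\\&\ge\mathbb E\psi(Y[\xi]-h)-\mathbb P(y^\circ\le z,\,x<h)-Ch .\end{aligned}$$

Here we used that $Y[\xi]=-x\le-x^\circ$ on $\{x\ge h\}$.

It remains to bound the last probability. The difference $d=y^\circ-y\ge0$ satisfies $d\ge2h-x+Pd$. With $k=\lfloor2z/h\rfloor+1$, iteration gives

$$y^\circ\ge k(2h-x)-\sum_{j=0}^{k-1}|P^jx-x| .$$

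On $\{y^\circ\le z,\,x<h\}$ the sum is therefore at least $kh/2$. By (5.2) and Jensen's inequality,

$$\|P^jx-x\|\le\sqrt{2j/(R\sigma)}\le2/\sqrt{hR}\qquad\text{for }j<k.$$

The event thus has probability at most $4h^{-3/2}R^{-1/2}\le Ch$. $\square$

**PROPOSITION 5.3.** *For $b_0\ge10h$ and $z>0$,*

$$\mathbb P\big(Y[Z^\Pi-b_0-2h]>(1+h)z\big)\le\mathbb P\big(Y[Z^\Gamma-b_0+8h]>(1-h)z\big)+Ch .$$

*The same inequality holds with $\Pi$ and $\Gamma$ interchanged.*

PROOF. Delete the nearest light cell strictly below the cell containing $z$, and the nearest light cell strictly above it. This leaves an upper interval $J$, a middle interval $J'$ containing $z$, and a lower interval $J''\subset(0,z/R]$.

The processes $\xi=Z_J-b_0$ and $\zeta=Z_{J'}$ satisfy (5.1) with $\sigma=\sup J'\ge z$, and Lemma 5.1 applies to $J'$. Applying (3.4) to $J''$ gives a process $\chi$ with

$$2|\chi|\le 2z/(R\varepsilon^2)\le hz,\qquad \|Z-b_0-\xi-\zeta-(1-P)\chi\|\le Ch^2 .$$

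By (3.2) and (3.3), it is enough to prove

$$\mathbb P(Y[\xi^\Pi+\zeta^\Pi-h]>z)\le\mathbb P(Y[\xi^\Gamma+\zeta^\Gamma+7h]>z)+Ch .$$

Lemma 5.1 and (3.2) give $\psi^\Pi(v)\le\psi^\Gamma(v+h)+Ch$ for every $v$. By Proposition 5.2, we may couple $\Phi[\xi^\Pi](0)$ and $\Phi[\xi^\Gamma](0)$ to within $h$, outside an event of probability $Ch$. Also, $\psi(v+c)=\psi(c-v^-)$ for $c\ge0$. Consequently,

$$\begin{aligned}\mathbb P(Y[\xi^\Pi+\zeta^\Pi-h]>z)&\le\mathbb E\psi^\Pi(Y[\xi^\Pi]+h)+Ch\\&\le\mathbb E\psi^\Gamma(Y[\xi^\Gamma]+3h)+Ch\\&\le\mathbb E\psi^\Gamma(Y[\xi^\Gamma+4h]-h)+Ch\\&\le\mathbb P(Y[\xi^\Gamma+\zeta^\Gamma+7h]>z)+Ch .\end{aligned}$$

The first and last steps use Lemma 5.2. The argument is symmetric in the two noises. $\square$

The second main result follows.

**THEOREM 5.2.** *There is an absolute constant $C$ such that (1.3) holds for all $0<\lambda<N$ and all $F$ with mean one.*

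PROOF. The case $t=0$ is in Theorem 5.1. Fix $t>0$, put $z=t\sqrt\lambda$, and define the nondecreasing function

$$p(r)=\mathbb P\big(Y[Z^\Gamma-r\beta]\le rz\big),\qquad r>0 .$$

We must compare $\mathbb P(W\le t)=\mathbb P(L\le z\sqrt\lambda)$ with $p(1)$.

Let $h'=C_0h(1+1/\beta)$, where $C_0$ is a sufficiently large absolute constant. We may assume $h'\le1/4$, since otherwise (1.3) is trivial. Theorem 4.1, (3.2) and Proposition 5.3 give

$$p(1-h')-Ch\le\mathbb P(W\le t)\le p(1+h')+Ch . \tag{5.6}$$

The constraint $Y[Z-r\beta]\le rz$ is convex in $(Z,r)$, and Gaussian measures are log-concave [3]. Hence $\log p$ is concave.

The variable $\Phi[Z^\Gamma-\beta/2]$ has mean $\beta/2$ and is at most $(\beta/2-Z^\Gamma)^+$. By Cauchy–Schwarz,

$$p(1/2)\ge\mathbb P(\Phi[Z^\Gamma-\beta/2]>0)\ge\beta^2/(4+\beta^2).$$

Concavity now gives

$$p(1+h')-p(1-h')\le\log\frac{p(1+h')}{p(1-h')}\le8h'\log(1+4\beta^{-2})\le Ch(1+\beta^{-2}).$$

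Together with (5.6), this proves the theorem. $\square$

**COROLLARY 5.1.** *Let $(N-\lambda_N)/\sqrt{\lambda_N}\to\beta\in(0,\infty)$, and let $F_N$ be any sequence of distributions with mean one. Let $Y_N$ be the minimal solution of (1.1) for the $N$th system. Then the Kolmogorov distances between $\sqrt{\lambda_N}\,W_N$ and $Y_N^+(0)$, and between $I_N/\sqrt{\lambda_N}$ and $Y_N^-(0)$, are $O(N^{-1/100})$.*

PROOF. Apply Theorems 5.1 and 5.2 to each system. $\square$

**6. Conclusion.** The Halfin–Whitt approximation depends on the whole service time distribution, but its error admits a bound that does not. A staffing level computed from (1.1) therefore attains its predicted delay probability, up to an error controlled by the offered load alone.

We leave three questions open. The first is the best uniform exponent. The discreteness of $I$ rules out a rate better than $\lambda^{-1/2}$ in (1.2), and our bound is far from this. The second is the extension to renewal arrivals, for which the contributions of different ranges of service times are no longer independent. The third is a uniform approximation of the mean waiting time, which does not follow from bounds on distribution functions.

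## APPENDIX

PROOF OF PROPOSITION 3.1. Monotonicity, subadditivity, convexity and the inequality for constants follow by induction on the iterates. If $|\chi|\le B$, induction also gives $Y[(1-P)\chi]\le\chi+B\le2B$. Subadditivity then gives (3.3).

For (3.1), let $Y_k$ be an iterate for $\xi$ and let $Y'=Y[\xi']$. Put $e=(Y_k^+-Y'^+)^+$, which is integrable. Since $Y_k\le\xi+PY_k^+$,

$$e+(Y'^--Y_k^-)^+=(Y_k-Y')^+\le(\xi-\xi')^++Pe .$$

Take expectations and let $k\to\infty$ to obtain $\mathbb E(\Phi[\xi']-\Phi[\xi])^+\le\mathbb E(\xi-\xi')^+$. Adding the symmetric inequality proves (3.1).

By subadditivity, the event in (3.2) implies $\Phi[\xi'-\xi-c]=0$. Since $\Phi[-c]=c$, the bound follows from (3.1) and Markov's inequality. $\square$

PROOF OF PROPOSITION 3.2. Let $P^*f(t)=\int f(t+s)F(ds)$. If $f$ is bounded and $Pf=f$ or $P^*f=f$, then

$$\int\mathbb E\big(f(0)-f(s)\big)^2F(ds)=0 .$$

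Thus $f$ is invariant under a nonzero shift. The noise is mixing, so $f$ is constant. By the Hahn–Banach theorem, the processes $(1-P)\chi$ with $\chi$ bounded are dense among the integrable processes of mean zero.

For such $\chi$ and $b\ge0$, the solution $Y[(1-P)\chi-b]$ is bounded. Taking expectations in its equation shows that its negative part has mean $b$. The first assertion follows by density and (3.1).

Now let $\mathbb E\xi<0$, and put $f=1\{Y[\xi]=\infty\}$. The equation gives $Pf\le f$. The means are equal, so $Pf=f$ and $f$ is constant. Since $\mathbb E\Phi[\xi]>0$, we have $f=0$.

Let $Y'$ be another finite solution with $\mathbb EY'^-=-\mathbb E\xi$. Minimality and equality of means give $Y'^-=\Phi[\xi]$. Hence $d=Y'-Y[\xi]\ge0$ satisfies $d=Pd$. Then $d\wedge1\ge P(d\wedge1)$, so $d\wedge1$ is constant by the same reasoning. It vanishes on $\{\Phi[\xi]>0\}$, and therefore $d=0$. $\square$

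PROOF OF LEMMA 3.1. Let $\mu=\sum_{k\ge0}(1+q)^{-k-1}F^{*k}$, which has total mass $1/q$. Put $\chi(t)=\int D(t-r)\mu(dr)$. Then $D=(1-P)\chi+q\chi$.

The variable $\chi(0)$ is the integral against $\mathcal N'$ of the predictable function

$$\phi(u,s)=\int g(-r-u-w(u),s)\,\mu(dr).$$

Let $U(\sigma)=\sum_{k\ge0}F^{*k}([0,\sigma])$. The renewal measure gives mass at most $U(\sigma)$ to any interval of length $\sigma$. Hence $0\le\phi\le U(\sigma)$ for $s\le\sigma$. By (2.4), $\mathbb E\int\phi(u,s)\,du=s/q$. The isometry therefore gives

$$\|\chi\|_2^2\le q^{-1}U(\sigma)\int sF'(ds).$$

Wald's identity for steps truncated at $\sigma$ gives $U(\sigma)\int(s\wedge\sigma)F(ds)\le2\sigma$. Since $\int sF'(ds)\le\int(s\wedge\sigma)F(ds)$, the lemma follows. $\square$

PROOF OF LEMMA 3.2. The process $f=(\chi-B)^+$ is integrable, and

$$(1-P)f\le1\{\chi>B\}\,(1-P)(\chi-B).$$

The left side has mean zero, so

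$$\|(1-P)f\|\le2\,\mathbb E\big[|(1-P)\chi|+|(1-P)B|;\,\chi>B\big].$$

Apply the same bound to $-\chi$, and use $\chi-\hat\chi=(\chi-B)^+-(-\chi-B)^+$. $\square$

PROOF OF LEMMA 5.1. We use the following result of Rio [20]. For every $\nu>0$, a Poisson variable $A$ of mean $\nu$ and a centered normal variable $A'$ of variance $\nu$ can be coupled so that

$$\mathbb E(A-\nu-A')^2\le C. \tag{A.1}$$

Cover $J$ by disjoint classes $[r,(1+\varepsilon^2)r)$. At most $Ca^6\varepsilon^{-2}\log R$ classes are needed. For each class, partition the time axis by a grid of mesh $\varepsilon^2r$, with an independent uniform offset. This divides $\mathbb R\times J$ into boxes.

Given the offsets, couple the Poisson count and the white noise mass of each box by (A.1), independently over boxes. Then fill in each noise inside the box from its conditional law. Both marginal laws are correct, and the joint law is stationary.

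On a box with left time endpoint $u_0$ and class $[r,(1+\varepsilon^2)r)$, replace $g(-u,s)$ by $g(-u_0,r)$. For each $s$, the two functions differ on a set of $u$ of measure at most $3\varepsilon^2s$. For either noise, the replacement therefore changes $Z_J(0)$ by at most $\sqrt3\,\varepsilon$ in $L^2$.

After the replacement, at most $1+\varepsilon^{-2}$ boxes of each class contribute. Their coupling errors are conditionally independent and centered, and each has variance at most $C/\lambda$. Thus

$$\|Z_J^\Pi-Z_J^\Gamma\|_2^2\le C\varepsilon^2+Ca^6\varepsilon^{-4}\lambda^{-1}\log R\le C\varepsilon^2+Ca^{-14}\log a\le C\varepsilon^2 .\qquad\square$$
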